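# The Buffon needle exponent of the four-corner Cantor set is one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $n$-th generation of the four-corner Cantor set has Favard length at most $C(\log n)^C/n$. This is sharp up to the power of the logarithm. The best previous bound was $n^{-1/5+\varepsilon}$. The same estimate holds for every non-collinear planar self-similar set of dimension one generated by homotheties with the open set condition. In particular, the neighbourhoods of each such set satisfy the conjectured Vitushkin inequality between Favard length and analytic capacity.

## 1. Introduction

For a compact set $E\subset\mathbb C$, let $E(r)$ be its closed $r$-neighbourhood and $\gamma(E)$ its analytic capacity. Its Favard length is
$$\operatorname{Fav}(E)=\frac1\pi\int_0^\pi|\operatorname{proj}_\theta E|\,d\theta .$$

Ransford, Younsi and Ai [RYA] study the function $\lambda\mapsto\gamma(h_\lambda(E))$ for a holomorphic motion $h$. They end with a question about a Cantor set of dimension one, citing the four-corner set as the standard example. For that example, even the motion $h_\lambda(z)=z+\lambda\bar z$ leads to a well-known open problem. A compact subset of a line has capacity one quarter of its length, so
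$$\gamma(h_{e^{2i\theta}}(E))=\tfrac12|\operatorname{proj}_\theta E|.$$
Thus $\operatorname{Fav}(E)$ is twice the mean of $\gamma(h_\lambda(E))$ over $|\lambda|=1$. The open half of Vitushkin's conjecture, $\operatorname{Fav}(E)\le C\gamma(E)$ (see [CT]), compares this mean with the value at $\lambda=0$.

For the $n$-th generation $\mathcal K_n$ of the four-corner set, $\gamma(\mathcal K_n)\approx n^{-1/2}$ by Mateu, Tolsa and Verdera [MTV]. Finding the decay rate of $\operatorname{Fav}(\mathcal K_n)$ is the Buffon needle problem of Peres and Solomyak [PS].

### Previous results

- **Lower bounds.** Mattila [Ma] proved $\operatorname{Fav}(K(2^{-N}))\gtrsim1/N$ for all the sets considered here. Bateman and Volberg [BaV] proved $\operatorname{Fav}(\mathcal K_n)\gtrsim(\log n)/n$.
- **The four-corner set.** Nazarov, Peres and Volberg [NPV] proved $\operatorname{Fav}(\mathcal K_n)\lesssim n^{-1/6+\varepsilon}$. The best known bound, $n^{-1/5+\varepsilon}$, is due to Marshall [Mar].
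- **Other homothetic sets.** Power laws are known for the one-dimensional gasket [BoV1] and for product sets under arithmetic hypotheses [LZ, BLV, LM]. For general separated systems with equal ratios, the best bound is $e^{-c\sqrt{\log N}}$, due to Bond and Volberg [BoV2].
- **Specially constructed sets.** The rate $1/N$ holds for several random models [PS, CDD]. For each $\alpha<1$, Jia, Mangiapanello, Marshall and Risner [JMMR] construct a self-similar set with rotations, depending on $\alpha$, with upper bound $N^{-\alpha}$.

### New results

**Theorem 1.** *Let $K\subset\mathbb R^2$ be the attractor of finitely many maps $S_i(z)=r_iz+e_i$, with $0<r_i<1$ and $\sum r_i=1$, satisfying the open set condition. Suppose that $K$ is not contained in a line. Then there is a constant $C$, depending only on the maps, such that*
$$\operatorname{Fav}\big(K(2^{-N})\big)\le C\,\frac{(\log N)^C}{N}\qquad(N\ge3).$$
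*In particular, together with [BaV], for $n\ge 3$,*
$$c\,\frac{\log n}{n}\le\operatorname{Fav}(\mathcal K_n)\le C\,\frac{(\log n)^C}{n}.$$

By Mattila's lower bound, the decay exponent is exactly $1$ for every such set.

**Corollary 2.** *For these sets, $\operatorname{Fav}(K(2^{-N}))\le C(\log N)^C\gamma(K(2^{-N}))^2$. Also $\operatorname{Fav}(K(r))\le C\gamma(K(r))$ for $0<r\le1$. The constants depend on $K$.*

*Proof.* Smooth the natural measure of $K$ at scale $2^{-N}$. The result $\nu$ has linear growth, and its Menger curvature satisfies $c^2(\nu)\lesssim\iint|z-z'|^{-1}d\nu\,d\nu\lesssim N$. Melnikov's inequality [Me] states that $\gamma(\operatorname{supp}\nu)\gtrsim\|\nu\|^{3/2}(\|\nu\|+c^2(\nu))^{-1/2}$. Hence $\gamma(K(2^{-N}))\gtrsim N^{-1/2}$, and Theorem 1 gives both claims. ∎

We do not determine the power of the logarithm, and we do not treat rotations or nonlinear maps. Vitushkin's conjecture for general sets remains open.

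### Method

As in [NPV], we study $L^2$ norms of projected measures and look for tall stacks of cells. Two ingredients replace the analysis of zeros of trigonometric products used there.

First, distinct cells decorrelate at high frequencies (Section 3). As a result, the growth of the $L^2$ norm over $O(\log N)$ generations controls the projection after $N$ generations.

Second, this growth is slow only in directions where the projected cells almost tile. We show that tiling with error $\delta$ occurs on a set of directions of measure about $\delta$ at most (Sections 4 and 5). This is a quantitative counterpart of the rigidity of tiling directions found by Kenyon [Ke].

## 2. Preliminaries and reduction

Unless stated otherwise, constants depend only on the maps $S_i$. Normalize so that $0\in K$ and $\operatorname{diam}K=1$. Let $\mu=\sum r_i(S_i)_*\mu$ be the natural probability measure.

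For a finite word $Q$, which we call a *cell*, let $S_Q$ be the corresponding composition and $r_Q$ its ratio. Put
$$K_Q=S_Q(K),\qquad z_Q=S_Q(0),\qquad \mu_Q=r_Q(S_Q)_*\mu .$$
Let $\mathcal D_k$ be the set of minimal words with $r_Q\le2^{-k}$. Fix an integer $k_0$ with $2^{-k_0}\le\min r_i$. Then $2^{-k-k_0}\le r_Q\le2^{-k}$ on $\mathcal D_k$, and $\mu=\sum_{Q\in\mathcal D_k}\mu_Q$.

We use three standard consequences of the open set condition [Hu]:

- $\mu\approx\mathcal H^1|_K$;
- $\mu(B(z,r))\approx r$ for $z\in K$ and $r\le1$ (*regularity*);
- a ball of radius $2^{-k}$ meets $O(1)$ of the sets $K_Q$, $Q\in\mathcal D_k$.

**Lemma 3.** *There is $c>0$ such that the following hold.*

(a) *For $Q\in\mathcal D_k$, the points within $\varepsilon2^{-k}$ of $\bigcup_{Q'\in\mathcal D_k\setminus\{Q\}}K_{Q'}$ have $\mu_Q$-measure $\lesssim\varepsilon^cr_Q$.*

(b) *There is a metric $\rho$ on $K$ with $\rho(z,z')\approx|z-z'|^2$.*

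(c) *$\int_{|\zeta|\le R}|\hat\mu(\zeta)|^4\,d\zeta\lesssim R^{1-c}$ for $R\ge1$.*

*Proof.* (a) By Schief's theorem [Sc], the open set $O$ in the open set condition can be chosen to meet $K$. Then $K_U\subset O$ for some word $U$. For every word $V$, the set $K_{VU}$ is at distance $\gtrsim r_V$ from $O^c$. So a point within $\varepsilon$ of $O^c$ has no occurrence of $U$ among the first $c\log(1/\varepsilon)-C$ letters of its address. Such points have measure $\lesssim\varepsilon^c$. Now apply $S_Q$, and note that $K_{Q'}\subset\overline{S_{Q'}O}$ does not meet $S_QO$.

For (b) and (c), we first show that for every line $W$, every $z\in K$ and every $r\le1$,
$$\mu\big(B(z,r)\cap W(\varepsilon r)\big)\lesssim\varepsilon^cr.\tag{2.1}$$
Since $K$ is not collinear, there are $q$ and $\kappa>0$ such that every line is at distance at least $\kappa$ from some cell of $\mathcal D_q$. Thus every cell of size at least $C\varepsilon r$ has a descendant of comparable mass that misses $W(\varepsilon r)$. Iterating $c\log(1/\varepsilon)$ times gives (2.1).

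(b) Let $\sigma(z,z')$ be the infimum of those $\varepsilon$ for which $z$ and $z'$ are joined by a chain in $K$ with steps at most $\varepsilon$. Both $\sigma$ and $\rho=\sigma^2$ satisfy the ultrametric inequality, and $\sigma\le|z-z'|$.

Suppose $\sigma(z_j,z_j')/|z_j-z_j'|\to0$ along a sequence. Stop each chain when it first leaves $B(z_j,|z_j-z'_j|/2)$, rescale, and pass to a Hausdorff limit. This gives a nondegenerate continuum inside a finite union of homothetic copies of $K$. It has finite positive length, so it is rectifiable. But by (2.1), $K$ has no approximate tangents and is therefore purely unrectifiable. This contradiction proves (b).

(c) Khalil [Kh, Corollary 1.8] proves the following. Suppose a compactly supported probability measure satisfies $\mu(B(z,r)\cap W(\varepsilon r))\le o(1)\,\mu(B(z,r))$ as $\varepsilon\to0$, uniformly over hyperplanes $W$, points $z$ of the support and $r\le1$. Then for every $\varepsilon'>0$ there is $\tau>0$ with
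$$|\{|\zeta|\le R:\ |\hat\mu(\zeta)|>R^{-\tau}\}|\lesssim R^{\varepsilon'}\qquad(R\ge1).$$
By (2.1) this applies to $\mu$, and we take $\varepsilon'=1/2$. Regularity and Plancherel's theorem give $\int_{|\zeta|\le R}|\hat\mu|^2\lesssim R$. So the integral in (c) is $\lesssim R^{1/2}+R^{1-2\tau}$. ∎

### Energies

Let $\pi_t(x,y)=x+ty$. Since we may exchange the coordinates, it suffices to bound $\int_{-1}^1|\pi_tK(2^{-N})|\,dt$. For real $n$, put
$$\Lambda_n(a)=2^{n-1}e^{-2^n|a|},\qquad\text{so that}\qquad\hat\Lambda_n(\xi)=(1+4^{-n}\xi^2)^{-1}.$$
Note that $\Lambda_{n+j}\le2^j\Lambda_n$ for $j\ge0$. For planar measures define, with $t$ suppressed from the notation,
$$\langle\alpha,\beta\rangle_n=\iint\Lambda_n(\pi_t(z-z'))\,d\alpha(z)\,d\beta(z'),\qquad\|\alpha\|_n^2=\langle\alpha,\alpha\rangle_n,\qquad E_n=\|\mu\|_n^2 .$$
This form is positive semidefinite, $\|\alpha\|_n$ is nondecreasing in $n$, and $E_n\gtrsim1$ for $n\ge0$. Because the maps are homotheties, $\|\mu_Q\|_n^2=r_QE_{n+\log_2r_Q}$. Hence
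$$r_QE_{n-k_0}\le\|\mu_Q\|^2_{k+n}\le r_QE_n\qquad(Q\in\mathcal D_k).\tag{2.2}$$

For a positive integer $D$, define the relative energy growth
$$\eta_D(t)=1-\frac{E_D(t)}{E_{10D}(t)}.$$

**Proposition 4.** *Let $D=\lceil C_*\log N\rceil$, where $C_*$ is a sufficiently large constant. For large $N$, and for all $t\in[-1,1]$ outside a set of measure $O(1/N)$,*
$$|\pi_tK(2^{-N})|\lesssim\frac{(\log N)^3}{N\,\eta_D(t)}.$$

**Proposition 5.** *For large $D$ and $2^{-D}\le\delta\le1$,*
$$|\{t\in[-1,1]:\eta_D(t)\le\delta\}|\lesssim D^C\delta .$$

*Proof of Theorem 1.* The exceptional directions of Proposition 4, together with those where $\eta_D\le1/N$, have measure $\lesssim D^C/N$. There we use the trivial bound $O(1)$. Split the other directions into $O(\log N)$ sets on which $\delta/2<\eta_D\le\delta$. By the two propositions, each set contributes $\lesssim D^C(\log N)^3/N$ to the integral. ∎

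## 3. Energy growth forces short projections

Define
$$X_{k,n}(t)=\sum_{Q\ne Q'\in\mathcal D_k}\big|\langle\mu_Q,\mu_{Q'}\rangle_{k+n+1}-\langle\mu_Q,\mu_{Q'}\rangle_{k+n}\big|.$$

**Lemma 6.** *For every large integer $n$ there is a set $Z_n$ with $|Z_n|\lesssim2^{-cn}$ such that, for all $k\ge0$,*
$$\int_{[-1,1]\setminus Z_n}X_{k,n}(t)\,dt\lesssim(k+1)2^{-cn}.$$

*Proof.* Write $n=j+p$ with $p=\lfloor\theta n\rfloor$. The small constant $\theta>0$ is chosen at the end. Put
$$\omega(\xi)=\min(|\xi|,|\xi|^{-1})^4,\qquad\Omega(t)=\int|\hat\mu(\xi,t\xi)|^4\,\omega(2^{-p}\xi)\,d\xi .$$
The substitution $\zeta=(\xi,t\xi)$ and Lemma 3(c) give
$$\int_{-1}^1\Omega\,dt\lesssim\sum_{R\in2^{\mathbb Z}}\omega(2^{-p}R)\min(R,R^{-c})\lesssim2^{-cp}.$$
So for some $c_1>0$ we have $\Omega\le2^{-2c_1p}$ outside a set $Z_n$ of measure $\lesssim2^{-c_1p}$.

Let $r=2^{-k-j}$. Split $Q$ and $Q'$ into descendants $T,T'\in\mathcal D_{k+j}$. The pair $(T,T')$ contributes $r^{-1}r_Tr_{T'}\,h_t(u(t))$, where
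$$u(t)=\frac{\pi_t(z_T-z_{T'})}r,\qquad h_t(u)=\iint(\Lambda_{p+1}-\Lambda_p)\Big(u+\frac{r_T}r\pi_tz-\frac{r_{T'}}r\pi_tz'\Big)\,d\mu(z)\,d\mu(z').$$
The shift of $u$ in this integral is less than $3$ in absolute value. Therefore
$$|h_t(u)|\lesssim2^pe^{-|u|},\qquad|h_t(u)|\lesssim2^{-p}e^{-|u|}\ \text{ if }|u|\ge4,\qquad|h_t(u)-h_{t'}(u)|\lesssim4^p|t-t'|.$$
Also $|\hat\Lambda_{p+1}-\hat\Lambda_p|^2\approx\omega(2^{-p}\xi)$ and $r_T\approx r_{T'}\approx r$. So Plancherel's theorem and Cauchy–Schwarz give $\|h_t\|_2^2\lesssim\Omega(t)$.

Put $\Delta=|z_T-z_{T'}|+r$. An elementary computation gives $\int_{-1}^1e^{-|u(t)|}dt\lesssim r/\Delta$. Regularity gives $\sum_{T'}r_{T'}/\Delta\lesssim k+n$ for each $T$.

*Close pairs: $\Delta\le2^{j/2}r$.* By Lemma 3(a), the cells $T$ occurring in such pairs have total mass $\lesssim2^{-cj}$. These pairs contribute $\lesssim(k+n)2^{p-cj}$ to the integral.

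*Distant pairs: $\Delta>2^{j/2}r$.* If $\{t\in[-1,1]:|u(t)|\le4\}$ is nonempty, then $|u'|\gtrsim\Delta/r$, so this set is an interval of length $\lesssim2^{-j/2}$. If the interval is not contained in $Z_n$, choose a point $t_0\notin Z_n$ in it. Replace $h_t$ by $h_{t_0}$ there, and change variables from $t$ to $u$. Including the range $|u|\ge4$, we get in all cases
$$\int_{[-1,1]\setminus Z_n}|h_t(u(t))|\,dt\lesssim\frac r\Delta\big(2^{-c_1p}+4^p2^{-j/2}+2^{-p}\big).$$

Summing over all pairs bounds the integral in the lemma by a constant times
$$(k+n)\big(2^{p-cj}+2^{-c_1p}+4^p2^{-j/2}+2^{-p}\big).$$
A sufficiently small $\theta$ gives the result. ∎

### Proof of Proposition 4

Put $m=10D+k_0$. By Lemma 6, if $C_*$ is large, then outside a set of $t$ of measure $O(1/N)$,
$$\sum_{k=0}^N\sum_{n=D}^{m}X_{k,n}(t)\le1.\tag{3.1}$$
Fix such a $t$, and write $E=E_{10D}(t)$ and $\eta=\eta_D(t)$. Let $P\ge1$ be a parameter.

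*Removing tall stacks.* Set $\mathcal A_0=\mathcal D_0$. Given $\mathcal A_{i-1}$, sort its descendants $Q\in\mathcal D_i$ according to the dyadic interval of length $2^{-i}$ containing $\pi_tz_Q$. If an interval receives more than $P$ cells, put all of them in $\mathcal B_i$. Put the remaining cells in $\mathcal A_i$. Each interval then holds at most $P$ cells of $\mathcal A_i$. Since the same was true at the previous stage, it holds $O(P)$ cells of $\mathcal B_i$.

Let $\alpha_i=\sum_{\mathcal A_i}\mu_Q$ and $\beta_i=\sum_{\mathcal B_i}\mu_Q$, and write $|\cdot|$ for total mass. Then $\alpha_{i-1}=\alpha_i+\beta_i$ and $\sum|\beta_i|\le1$. We claim that
$$\sup_a\int\Lambda_i(a-\pi_tz)\,d\alpha_i(z)\lesssim P,\qquad\|\beta_i\|^2_{i+m}\lesssim PE\,|\beta_i|.\tag{3.2}$$
The first bound is immediate. For the second, take $Q,Q'\in\mathcal B_i$ and let $s=2^i|\pi_t(z_Q-z_{Q'})|$. If $s\le4$, then $\langle\mu_Q,\mu_{Q'}\rangle_{i+m}\lesssim2^{-i}E$ by Cauchy–Schwarz and (2.2). If $s>4$, this inner product is $\lesssim2^{-i}e^{-s}$. For fixed $Q$, each unit range of $s$ contains $O(P)$ cells $Q'$. This proves (3.2).

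*Half the mass is soon removed.* Let $k\le N$. Separate the diagonal terms, and use (2.2) and $\|\alpha_k\|_k\le\|\alpha_k\|_{k+D}$. This gives
$$|\alpha_k|\,\eta E\le\|\alpha_k\|^2_{k+m}-\|\alpha_k\|_k^2+\sum_{n=D}^mX_{k,n}.$$
Next write $\alpha_k=\alpha_{k+m}+\sum_{k<i\le k+m}\beta_i$ and expand the square. By (3.2) and $\|\beta_i\|_{k+m}\le\|\beta_i\|_{i+m}$,
$$\|\alpha_k\|_{k+m}^2\le\|\alpha_{k+m}\|_{k+m}^2+CmPE\sum_{k<i\le k+m}|\beta_i|.$$
Let $q=\lfloor N/(2m\log_2N)\rfloor$, and sum over $k=0,m,\dots,(q-1)m$. The norms telescope, and $\|\alpha_{qm}\|^2_{qm}\lesssim P$. With (3.1) we obtain
$$q\,\eta\,|\alpha_{qm}|\le C_1mP.$$
Choose $P=q\eta/(2C_1m)\approx N\eta/(\log N)^3$. If this number is less than $1$, the proposition is trivial. Otherwise $|\alpha_{qm}|\le1/2$.

*Iteration.* Let $F(n)=|\pi_tK(2^{-n})|$, and suppose $n\ge qm+k_0$. A stack removed at stage $i\le qm$ has mass $\gtrsim P2^{-i}$. Its $2^{-n}$-neighbourhood projects into an interval of length $O(2^{-i})$. So the removed cells contribute $O(1/P)$ to $F(n)$ in total.

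A surviving cell $Q\in\mathcal A_{qm}$ contributes at most $r_QF(n-qm-k_0)$. Therefore
$$F(n)\le C/P+\tfrac12F(n-qm-k_0).$$
Starting from $n=N$, we can iterate this $\lceil\log_2N\rceil$ times. The result is $F(N)\lesssim1/P+1/N$, as required. ∎

## 4. Approximate tilings occur in few directions

The next lemma concerns a measure whose projection is almost constant and almost one-to-one, and whose heights vary by jumps. The jumps are encoded by requiring a function comparable to a *squared* distance to satisfy the triangle inequality. In this section, constants depend only on $C_0$.

**Lemma 7.** *Let $C_0\ge1$, let $L\ge2$ be an integer, and let $2^{-L}\le\delta\le1$ and $0<v\le C_0$. Let $\nu$ be a finite measure on $\mathbb R\times[-1,1]$, and let $G\subset[0,1)$.*

*Suppose that for each $t\in G$ the projection $\pi_t\nu$ has a density $f_t$. Let $\nu_a$ be the conditional law of $y$ given $\pi_t=a$; where $f_t(a)=0$, it may be any probability measure on $[-1,1]$. Put*
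$$\Delta(a,b)=\iint|y-y'|^2\,d\nu_a(y)\,d\nu_b(y').$$
*Suppose also that for each $t\in G$ there are a number $M_t\in[1/C_0,C_0]$ and a symmetric measurable function $d:[-3,3]^2\to[0,C_0]$ satisfying the triangle inequality, not necessarily zero on the diagonal, such that:*

1. $\int_{-3}^3|f_t-M_t|^2\le C_0\delta$.
2. *$\Delta\le C_0d$ everywhere, and $d(a,b)\le C_0\big(\Delta(a,b)+v|a-b|^2+\delta\big)$ whenever $f_t(a)f_t(b)>0$.*
3. *The integral of $d(a,b)f_t(a)f_t(b)$ is at least $v/C_0$ over $[-1,1]^2$, and at most $C_0v$ over $[-3,3]^2$.*
4. *Its integral over $\{(a,b)\in[-3,3]^2:|a-b|\le2^{-L}\}$ is at most $C_02^{-L}\delta$.*

*Then $G$ has outer measure $\lesssim L^C\delta/v$.*

*Proof.* We may assume that $\delta/v$ is smaller than a suitable constant. Fix $t\in G$. By hypothesis 1, within $[-3,3]$,
$$|\{f_t<M_t/2\}|+\int_{\{f_t>2M_t\}}f_t\lesssim\delta .$$
Hence hypotheses 3 and 4 also hold without the weights $f_t(a)f_t(b)$, with different constants.

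Let $A(a)$ and $\operatorname{var}(a)$ be the mean and variance of $\nu_a$. Then
$$\Delta(a,b)=|A(a)-A(b)|^2+\operatorname{var}(a)+\operatorname{var}(b).$$
Let $\bar A$ be the mean of $A$ on $[-3,3]$. Hypotheses 2–4 give
$$\int_{-3}^3|A-\bar A|^2\lesssim v,\qquad\int_{-3}^3\operatorname{var}\lesssim\delta.\tag{4.1}$$
Let $\chi(a)=\min(1,(2-|a|)_+)$ and $B=\chi\,(A-\bar A)$. For integers $k\ge0$, put
$$u_k=\delta+\int_{|\xi|\ge2^k}|\hat B(\xi)|^2\,d\xi .$$

**Step 1: $u_k$ cannot decrease quickly.** We show that
$$u_0\approx v,\qquad u_L\lesssim\delta,\qquad2^{-k}v\lesssim u_k\lesssim2^{l-k}u_l\quad(k\le l).\tag{4.2}$$
Define
$$W_k=2^k\iint_{|a-b|\le2^{-k}}\chi(a)^2\,d(a,b)\,da\,db,\qquad V_k=\int\min(1,4^{-k}\xi^2)|\hat B|^2\,d\xi .$$

For $a,b\in[-1,1]$, divide $[a,b]$ into $2^{l+1}$ equal parts and apply the triangle inequality. Integrating and changing variables in each term gives $v\lesssim2^lW_l$.

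For the part of $W_k$ where $\chi(a)\ge2^{1-k}$, use $2^{l-k}$ equal parts. The weight $\chi$ is comparable at all the division points, so this part is $\lesssim2^{l-k}W_l$. The remaining part is $\lesssim4^{-k}v$, because
$$d(a,b)\le\tfrac16\int_{-3}^3\big(d(a,a')+d(a',b)\big)\,da'.$$
Together these estimates give
$$2^{-k}v\lesssim W_k\lesssim2^{l-k}W_l\qquad(k\le l).\tag{4.3}$$

By Plancherel's theorem, $V_k\approx2^k\iint_{|a-b|\le2^{-k}}|B(a)-B(b)|^2$. Also
$$B(a)-B(b)=\chi(a)\big(A(a)-A(b)\big)+\big(\chi(a)-\chi(b)\big)\big(A(b)-\bar A\big).$$
So hypothesis 2, (4.1) and (4.3) yield
$$V_k\lesssim W_k\lesssim V_k+4^{-k}v+\delta .$$
In particular $u_k\lesssim W_k+\delta$. Conversely, $V_{k+j}\le u_k+4^{-j}V_k$, so
$$W_k\lesssim2^jW_{k+j}\lesssim2^ju_k+2^{-j}W_k .$$
For a large constant $j$, the last term can be absorbed. Thus $u_k\approx W_k+\delta$. Now (4.2) follows from (4.3) and hypotheses 3 and 4.

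**Step 2: a second direction in $G$ prevents $u_k$ from decreasing.** Call an integer $l$ *occupied* if some $t'\in G$ satisfies $2^{-l-1}<|t'-t|\le2^{-l}$. We claim that for every occupied $l>k$,
$$u_k-u_{k+1}\lesssim4^{l-k}\delta+\big(4^{k-l}+2^{-k}\big)u_k.\tag{4.4}$$
This is trivial if $l=k+1$. Otherwise put $h=2^{-k}$ and $s=t'-t$, so that $|s|\le h/4$.

Fix a real smooth $\phi$ supported in $[-\frac12,\frac12]$, with $\int\phi=0$ and $\hat\phi\ne0$ on $1\le|\xi|\le2$. The derivative of a nonnegative bump will do. For $|a|\le2$, consider
$$I(a)=\int\Big[\phi\Big(\frac{\pi_{t'}z-sA(a)-a}h\Big)-\phi\Big(\frac{\pi_tz-a}h\Big)\Big]\,d\nu(z).$$
Since $\int\phi=0$,
$$|I(a)|\lesssim e(a):=\int_{|b-a|\le h}\big(|f_t-M_t|+|f_{t'}-M_{t'}|\big)\,db .$$
On the other hand, $\pi_{t'}z=\pi_tz+sy$, so
$$I(a)=\int_{|b-a|\le h}f_t(b)\int\Big[\phi\Big(\frac{b-a+s(y-A(a))}h\Big)-\phi\Big(\frac{b-a}h\Big)\Big]\,d\nu_b(y)\,db .$$
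Replace $f_t$ by $M_t$, at cost $O(e(a))$. Then apply Taylor's formula, noting that $\int|y-A(a)|^2d\nu_b\lesssim d(a,b)$. With
$$\Phi(a)=\frac1h\int\phi'\Big(\frac{b-a}h\Big)A(b)\,db,$$
the linear term equals $M_ts\,\Phi(a)$. We obtain
$$|\Phi(a)|\lesssim\frac{e(a)}{|s|}+\frac{|s|}{h^2}\int_{|b-a|\le h}d(a,b)\,db .$$
Cauchy–Schwarz and $d^2\lesssim d$ now give
$$\int\chi^2\Phi^2\lesssim(h/s)^2\delta+(s/h)^2W_k .$$

By (4.1), $\chi\Phi$ differs from $h^{-1}\int\phi'((b-a)/h)B(b)\,db$ by a function of squared $L^2$ norm $\lesssim h^2v\lesssim2^{-k}u_k$. The Fourier multiplier of this last operator is bounded below in modulus on $2^k\le|\xi|\le2^{k+1}$. This proves (4.4).

**Step 3: many integers are unoccupied.** Since $G$ has only countably many isolated points, we may assume that $t$ is not one of them. Put $x_k=\log_2(u_k/\delta)$. This sequence is nonincreasing, and by (4.2),
$$x_0=\log_2(v/\delta)+O(1)\le L+C,\qquad x_L\le C.$$
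Let $Y_*=C_2\log L$, where $C_2$ is a large constant.

Suppose that $x_k\ge Y\ge Y_*$, so in particular $k<L$. Let $p\ge k$ be the first integer such that $(p,p+Y/8]$ contains no occupied integer, with $p=\infty$ if there is none.

For $k\le i<p$, the integer $\min(p-1,i+\lfloor Y/8\rfloor)$ does not have this property. So there is an occupied $l$ with
$$\min(p,i+Y/8)\le l\le i+Y/4 .$$
Since $u_{i+1}\approx u_i$, inequality (4.4) shows that, as long as $x_i\ge3Y/4$,
$$x_i-x_{i+1}\lesssim2^{-Y/4}+4^{i-p}+2^{-i}.$$
The sum of the right side over $k\le i<\min(p,L)$ is $O(1)$. By induction,
$$x_i\ge Y-C\ge3Y/4\qquad\text{for }k\le i\le\min(p,L).$$
Because $x_L\le C$, this forces $p<L$.

Let $q$ be the first occupied integer after $p$. Then $q-p>Y/8$, and (4.2) gives
$$x_q\ge Y':=Y-(q-p)-C,\qquad\text{where }Y'\le7Y/8 .$$

Start with $(k,Y)=(0,x_0)$, and replace $(k,Y)$ by $(q,Y')$ until $Y<Y_*$. This takes $O(\log L)$ rounds. We obtain $O(\log L)$ disjoint intervals $(p,q)$ containing no occupied integer, with
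$$\sum(q-p)\ge\log_2(v/\delta)-C\log L.\tag{4.5}$$

**Step 4: counting.** Call a dyadic interval *thin* if exactly one of its halves meets $G$. Let $I_l$ be the dyadic interval of length $2^{-l}$ containing $t$.

For each interval $(p,q)$ above, $G\cap I_{p+1}$ lies within $2^{-q}$ of $t$. It therefore meets at most three dyadic intervals of length $2^{-q}$. So all but at most two of $I_{p+1},\dots,I_{q-1}$ are thin. By (4.5), $t$ lies in at least $\log_2(v/\delta)-C\log L$ thin subintervals of $[0,1)$.

The points of $G$ that lie in at least $j$ such thin intervals have outer measure at most $2^{-j}$. Indeed, each time a uniformly random point of $[0,1)$ enters a thin interval, it passes to the half that misses $G$ with conditional probability $1/2$. The lemma follows. ∎

## 5. Proof of Proposition 5

We may assume that $\delta$ is smaller than a suitable constant. In this section put $m=10D$ and $G=\{t:\eta_D(t)\le\delta\}$.

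In Steps 1–3 we fix $t\in G$, and write $E=E_m(t)$ and $\mu_t=\pi_t\mu$. Thus $E_m-E_D\le\delta E$. The integer $n$ ranges over $[2D,4D]$, and $w=2^{-n}$. For a dyadic interval $I$ of length $w$, let $M_I=\mu_t(I)/w$, and let $I^*$ be the concentric interval of length $9w$.

**Step 1: for each $n$, the intervals with $M_I\ge cE$ have total $\mu_t$-measure at least $c$.**

Put $g_n(z)=(\Lambda_n*\mu_t)(\pi_tz)$ and $h=(\Lambda_{2n}-\Lambda_n)*\mu_t$. Apply Cauchy–Schwarz on the Fourier side to the pairing of $|h|$ with $\mu_t$. Since $|h|$ and $h$ have the same first-order Sobolev norm,
$$\int|g_{2n}-g_n|\,d\mu\le E_{2n}^{1/2}\Big(\int|h|^2+4^{-2n}|h'|^2\Big)^{1/2}\le E_{2n}^{1/2}(E_{2n}-E_n)^{1/2}\le\sqrt\delta\,E .$$

Generate $z\sim\mu$ as $z=S_Q(z')$, where $Q\in\mathcal D_n$ is chosen with probability $r_Q$ and $z'\sim\mu$ is independent of $Q$. The contribution of $\mu_Q$ to $g_{2n}(z)$ is $\Gamma=g_{2n+\log_2r_Q}(z')$. It satisfies
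$$\Gamma\le g_{2n}(z),\qquad\Gamma\le2^{k_0}g_{n-k_0}(z'),\qquad\mathbb E\,\Gamma\ge E_D .$$
Consequently
$$\mathbb E\min(g_n(z),\Gamma)\ge(1-\delta-\sqrt\delta)E\ge E/2 .$$
Let $\mathcal Q$ consist of the cells of $\mathcal D_n$ that contain a point where $g_n>E/4$. By independence,
$$E/2\le E/4+2^{k_0}E\sum_{Q\in\mathcal Q}r_Q .$$
So the cells of $\mathcal Q$ have total mass $\gtrsim1$.

The function $\Lambda_n*\mu_t$ has integral $1$ and changes by a bounded factor over distances $O(w)$. Hence the intervals $I$ that meet the projections of these cells have total length $\lesssim1/E$, and total mass $\gtrsim1$. Discarding those with $M_I<cE$, for small $c$, proves the claim.

**Step 2: on many of these intervals the projection almost tiles.** Put
$$f_t(a)=2^{m-1}\mu_t\big([a-2^{-m},a+2^{-m}]\big),$$
and let $\bar f_I$ be its mean on $I^*$. Define
$$\operatorname{osc}(I)=\int_{I^*}|f_t-\bar f_I|^2,$$
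$$\operatorname{far}(I)=2^m(\mu\times\mu)\big\{(z,z'):\ \pi_tz\in I^*,\ |\pi_t(z-z')|\le3\cdot2^{-m},\ |z-z'|>2^{-5D}\big\}.$$
By Plancherel's theorem,
$$\sum_I\operatorname{osc}(I)\lesssim\sup_{|a|\le9w}\|f_t-f_t(\cdot+a)\|_2^2\lesssim\int\min(1,w^2\xi^2)\,\hat\Lambda_m|\hat\mu_t|^2\,d\xi\lesssim E_m-E_n\le\delta E .$$
Points more than $2^{-5D}$ apart lie in different cells of $\mathcal D_{5D}$. So by (2.2),
$$\sum_I\operatorname{far}(I)\lesssim\sum_{Q\ne Q'\in\mathcal D_{5D}}\langle\mu_Q,\mu_{Q'}\rangle_m\le E_m-E_{5D-k_0}\le\delta E .$$

Call $I$ *good* if
$$M_I\ge cE\qquad\text{and}\qquad\operatorname{osc}(I)+\operatorname{far}(I)\le C_3\delta M_I^2w.\tag{5.1}$$
The intervals that satisfy the first condition but not the second have total mass $\sum M_Iw\lesssim1/C_3$. So for a large constant $C_3$, the good intervals have mass at least some $c_3>0$, for every $n$.

For a good interval we have $\bar f_I\approx M_I$. The lower bound is clear. For the upper bound, the integral of $f_t$ over the middle half of $I$ is at most $M_Iw$, and we apply the bound on $\operatorname{osc}(I)$.

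**Step 3: choosing a scale.** For $z_0=(x_0,y_0)\in K$, define
$$T_n=\{z\in K:|\pi_t(z-z_0)|\le2^{-n}\},\qquad H_n=\operatorname{diam}T_n,\qquad U_n=\iint_{T_n\times T_n}|z-z'|^2\,d\mu\,d\mu .$$
The sequences $H_n$ and $U_n$ are nonincreasing. By regularity, $2^{-n}\lesssim H_n\le1$ and $2^{-4n}\lesssim U_n\le1$. Telescoping their logarithms shows that, for a large constant $C_4$,
$$H_{n-2}\le C_4H_{n+1},\qquad U_{n-2}\le C_4U_{n+1}\tag{5.2}$$
for all but a proportion $c_3/2$ of the integers $n\in[2D,4D]$.

Let $G(z_0)$ be the set of $t\in G$ for which some $n\in[2D,4D]$ satisfies (5.2) and has $\pi_tz_0$ in a good interval $I$. For each $t\in G$, averaging over $n$ gives $\mu\{z_0:t\in G(z_0)\}\ge c_3/2$. By Fubini's theorem, it now suffices to prove that for every $z_0\in K$,
$$|G(z_0)|\lesssim D^C\delta.\tag{5.3}$$

For $t\in G(z_0)$, choose such an $n$. Then choose powers of two $H,M,v$ with
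$$H\ge\max(H_{n-2},w),\qquad H\approx H_n,\qquad M\approx M_I,\qquad v\approx\frac{U_n}{(HMw)^2}.$$
We have $\mu(T_n)\approx Mw$ and $1\lesssim M\lesssim 2^{4D}$. We claim that
$$\max\big(1/M,\ (w/H)^2\big)\lesssim v\lesssim1.\tag{5.4}$$

The upper bound is immediate. Since $\mu(T_n)\gtrsim w$, a ball of radius $cw$ carries at most half the mass of $T_n$. This gives $U_n\gtrsim w^2(Mw)^2$, that is, $v\gtrsim(w/H)^2$.

For the remaining bound, take two points of $T_n$ at distance $H_n$. The parts of $K$ within $cw$ of these points lie in $T_{n-2}$, and each has mass $\gtrsim w$. Every point of $T_n$ is at distance $\gtrsim H$ from one of these two parts. Hence $U_{n-2}\gtrsim H^2\cdot Mw\cdot w$, and (5.2) gives $v\gtrsim1/M$.

**Step 4: applying Lemma 7.** Fix $z_0$. There are $O(D^4)$ possible choices of $(n,H,M,v)$. Fix one, and let $G'$ be the corresponding part of $G(z_0)$. Cover $[-1,1]$ by disjoint intervals $J=[t_0,t_0+w/H)\subset[-2,2]$. We show that
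$$|G'\cap J|\lesssim D^C\delta M\,|J|.\tag{5.5}$$

Let $z=(x,y)\sim\mu$. Let $\tilde z$ be $z$ plus an independent horizontal displacement, uniform on $[-2^{-m},2^{-m}]$. Let $\nu$ be $(Mw)^{-1}$ times the law of
$$\Big(\frac{\pi_{t_0}(\tilde z-z_0)}w,\ \frac{y-y_0}H\Big),$$
restricted to $\mathbb R\times[-1,1]$. This measure is the same for all $t\in J$.

Take $t=t_0+sw/H\in G'\cap J$. The map $\pi_s$ sends the displayed point to $\pi_t(\tilde z-z_0)/w$. If this value lies in $[-3,3]$, then $z\in T_{n-2}$, so $|y-y_0|\le H$. The restriction therefore removes nothing over $[-3,3]$, and there $\pi_s\nu$ has density $f_t(\pi_tz_0+wa)/M$.

For $|a|\le3$, let $\mu^a$ be the normalized restriction of $\mu$ to
$$\{z:|\pi_t(z-z_0)-wa|\le2^{-m}\}.$$
If this set has measure zero, let $\mu^a$ be the point mass at $z_0$. The conditional law $\nu_a$ is the law of $(y-y_0)/H$ under $\mu^a$. With $\rho$ from Lemma 3(b), put
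$$d(a,b)=H^{-2}\iint\rho(z,z')\,d\mu^a(z)\,d\mu^b(z').$$
This function is symmetric, is bounded by a constant, and satisfies the triangle inequality. We check the four hypotheses of Lemma 7, with $L=m-n\in[6D,8D]$.

1. This follows from the bound on $\operatorname{osc}(I)$ in (5.1), with the constant $\bar f_I/M\approx1$.

2. We have $|y-y'|^2\lesssim\rho(z,z')\lesssim|y-y'|^2+|\pi_t(z-z')|^2$. Thus $\Delta\lesssim d$. Where both densities are positive,
$$d(a,b)\lesssim\Delta(a,b)+(w/H)^2|a-b|^2+4^{-m}H^{-2}.$$
Here $(w/H)^2\lesssim v$ by (5.4). The last term is at most $\delta$, because $H\ge2^{-4D}$.

3. The integral over $[-1,1]^2$ is $\gtrsim U_{n+1}/(HMw)^2$. The integral over $[-3,3]^2$ is $\lesssim U_{n-2}/(HMw)^2$. By (5.2), both bounds are comparable to $v$.

4. Pairs with $|z-z'|\le2^{-5D}$ have $H^{-2}\rho\lesssim4^{-D}\le\delta$. They contribute $\lesssim2^{-L}\delta$, since the density has bounded $L^2$ norm on $[-3,3]$. The other pairs contribute $\lesssim2^{-L}\operatorname{far}(I)/(M^2w)\lesssim2^{-L}\delta$.

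Lemma 7 and the bound $v\gtrsim1/M$ now give (5.5).

**Step 5: summing over $J$.** Suppose $J$ contains a direction of $G'$. The set $T_n$ for that direction has mass $\gtrsim Mw$ and lies in $\{|y-y_0|\le H\}$. Hence for every $t\in J$,
$$\mu\{z:|\pi_t(z-z_0)|\le2w\}\gtrsim Mw .$$
On the other hand, regularity gives
$$\int_{-2}^2\mu\{z:|\pi_t(z-z_0)|\le2w\}\,dt\lesssim\int\min\Big(1,\frac w{|z-z_0|}\Big)\,d\mu(z)\lesssim Dw .$$
So the intervals $J$ that meet $G'$ have total length $\lesssim D/M$. This cancels the factor $M$ in (5.5), and we get $|G'|\lesssim D^C\delta$.

Summing over the $O(D^4)$ choices of parameters proves (5.3). This completes the proof of Proposition 5, and hence of Theorem 1. ∎

## References

- [BaV] M. Bateman, A. Volberg, *An estimate from below for the Buffon needle probability of the four-corner Cantor set*, Math. Res. Lett. 17 (2010).
- [BLV] M. Bond, I. Łaba, A. Volberg, *Buffon's needle estimates for rational product Cantor sets*, Amer. J. Math. 136 (2014).
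- [BoV1] M. Bond, A. Volberg, *The power law for Buffon's needle landing near the Sierpinski gasket*, arXiv:0911.0233.
- [BoV2] M. Bond, A. Volberg, *Buffon's needle landing near Besicovitch irregular self-similar sets*, Indiana Univ. Math. J. 61 (2012).
- [CDD] A. Chang, D. Dąbrowski, G. Del Nin, *Favard length of non-homogeneous random disc-like Cantor sets*, arXiv:2609.33557.
- [CT] A. Chang, X. Tolsa, *Analytic capacity and projections*, J. Eur. Math. Soc. 22 (2020).
- [Hu] J. Hutchinson, *Fractals and self-similarity*, Indiana Univ. Math. J. 30 (1981).
- [JMMR] K. Jia, L. Mangiapanello, C. Marshall, V. Risner, *Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets*, arXiv:2610.22908.
- [Ke] R. Kenyon, *Projecting the one-dimensional Sierpinski gasket*, Israel J. Math. 97 (1997).
- [Kh] O. Khalil, *Exponential mixing via additive combinatorics*, arXiv:2305.00527.
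- [LM] I. Łaba, C. Marshall, *Vanishing sums of roots of unity and the Favard length of self-similar product sets*, Discrete Anal. (2022).
- [LZ] I. Łaba, K. Zhai, *The Favard length of product Cantor sets*, Bull. London Math. Soc. 42 (2010).
- [Ma] P. Mattila, *Orthogonal projections, Riesz capacities, and Minkowski content*, Indiana Univ. Math. J. 39 (1990).
- [Mar] C. Marshall, *Improved power laws for the Favard length problem in all dimensions*, arXiv:2509.02882.
- [Me] M. Melnikov, *Analytic capacity: discrete approach and curvature of measure*, Sb. Math. 186 (1995).
- [MTV] J. Mateu, X. Tolsa, J. Verdera, *The planar Cantor sets of zero analytic capacity and the local T(b)-theorem*, J. Amer. Math. Soc. 16 (2003).
- [NPV] F. Nazarov, Y. Peres, A. Volberg, *The power law for the Buffon needle probability of the four-corner Cantor set*, Algebra i Analiz 22 (2010).
- [PS] Y. Peres, B. Solomyak, *How likely is Buffon's needle to fall near a planar Cantor set?*, Pacific J. Math. 204 (2002).
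- [RYA] T. Ransford, M. Younsi, W.-H. Ai, *Continuity of capacity of a holomorphic motion*, arXiv:2004.05266.
- [Sc] A. Schief, *Separation properties for self-similar sets*, Proc. Amer. Math. Soc. 122 (1994).
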